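\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\SL}{SL}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\I{\mathcal{I}}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{prop}[Theo]{Proposition}
\newtheorem{lemma}[Theo]{Lemma}
\newtheorem{coro}[Theo]{Corollary}
\newtheorem{defi}[Theo]{Definition}
\theoremstyle{definition}
\newtheorem{rk}[Theo]{Remark}

\title{Non-flat surface bundles over three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study flat connections on surface bundles. For every $g\geqslant 3$, we construct a bundle with fibre of genus $g$ over a closed $3$-manifold which has no flat connection. For $g\geqslant 6$ the monodromy can be taken in the Torelli group, so this group cannot be realized by diffeomorphisms of class $C^2$. The obstruction is an integral lift of the Maslov index of curves. We compute it with the Dehn twist formula used by Abouzaid \cite{Ab08} and Perrier \cite{Per19}.
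\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Flat surface bundles}

Let $S_g$ be a closed oriented surface of genus $g\geqslant 2$ and $\Mod(S_g)$ its mapping class group. All diffeomorphisms of surfaces preserve the orientation. We write $\Diff^{1+}(S_g)$ for the group of $C^1$ diffeomorphisms with H\"older continuous derivative. It contains the $C^2$ diffeomorphisms.

By the theorem of Earle and Eells \cite{EE69}, smooth oriented $S_g$-bundles over a connected manifold $M$ correspond to conjugacy classes of morphisms $\rho:\pi_1(M)\to\Mod(S_g)$.

\begin{defi}
The bundle with monodromy $\rho$ is \emph{flat} if $\rho$ lifts to a morphism $\pi_1(M)\to\Diff^\infty(S_g)$. It is \emph{$C^{1+}$-flat} if $\rho$ lifts to $\Diff^{1+}(S_g)$.
\end{defi}

Equivalently, a bundle is flat when its total space has a smooth foliation complementary to the fibres. Every bundle over a circle is flat, and non-flat bundles are known over bases of each dimension at least four. It is a well-known problem to decide whether they exist over bases of dimension two or three; see \cite{KM05} and the survey \cite{MT19} for background. To our knowledge, no example was known in either dimension. We settle the problem in dimension three.

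\begin{Theo}\label{Theo:main}
There is a closed, oriented, aspherical $3$-manifold $M$ with the following property. For every $g\geqslant3$, some smooth oriented $S_g$-bundle over $M$ is not $C^{1+}$-flat. If $g\geqslant 6$, it can be chosen so that its monodromy acts trivially on $H_1(S_g,\Z)$.
\end{Theo}

Here $M$ is a graph manifold with four pieces. It is described in Subsection \ref{subsection:base}.

\begin{rk}
The first non-flat surface bundles are due to Morita \cite{Mor87}. They are detected by characteristic classes of degree at least six. Markovic \cite{Mar07} proved that $\Mod(S_g)$ does not lift to the homeomorphism group for $g\geqslant 6$, and Franks and Handel \cite{FH09} proved that it does not lift to $\Diff^1(S_g)$ for $g\geqslant 3$. See also \cite{BCS13}. Since $\Mod(S_g)$ is finitely presented, these theorems give non-flat bundles over closed $4$-manifolds.

In lower dimensions, several results point towards flexibility. Kotschick and Morita \cite{KM05} showed that a bundle over a surface becomes flat after a fibre sum with a trivial bundle. Nariman \cite{Nar17} showed that a bundle of large fibre genus over a $3$-manifold is cobordant to a flat one. So, for large $g$, no cobordism invariant can detect the bundles of Theorem \ref{Theo:main}.
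\end{rk}

\subsection{Realization of groups of mapping classes}

The \emph{Torelli group} $\I_g\subset\Mod(S_g)$ consists of the classes which act trivially on $H_1(S_g,\Z)$. Theorem \ref{Theo:main} comes from a system of four relations which cannot be realized by diffeomorphisms.

\begin{Theo}\label{Theo:relations}
Let $g\geqslant3$. There are classes $\varphi_0,\varphi_1,\varphi_2\in\I_g$ and $\psi_0,\psi_1,\psi_2\in\Mod(S_g)$ with
\begin{equation}\label{eqn:relations}
\varphi_1\varphi_0=\varphi_2,\qquad \varphi_i\psi_i=\psi_i\varphi_i\quad(i=0,1,2),
\end{equation}
such that no representatives of these classes in $\Diff^{1+}(S_g)$ satisfy \eqref{eqn:relations}. If $g\geqslant 6$, the $\psi_i$ can be chosen in $\I_g$ as well.
\end{Theo}

This has the following immediate consequence.

\begin{coro}\label{coro:Torelli}
For $g\geqslant6$, the projection $\Diff^{1+}(S_g)\to\Mod(S_g)$ has no section over $\I_g$.
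\end{coro}

The closest earlier result is that of Chen and Markovic \cite{CM20}, who exclude realizations of the Torelli group by area-preserving homeomorphisms. Corollary \ref{coro:Torelli} requires more regularity, but it assumes no invariant measure.

\begin{rk}
We do not decide whether every surface bundle over a surface is flat. Nor do we treat fibres of genus two, or realizations by homeomorphisms or $C^1$ diffeomorphisms.
\end{rk}

\subsection{Relation with \cite{Per19}}

Following Abouzaid \cite{Ab08}, Perrier studies Lagrangian cobordism groups of $S_g$ through the action of $\Mod(S_g)$. A Dehn twist is an iterated surgery, so it acts on classes of curves by
\[ [T_\alpha\beta]=[\beta]+(\beta\cdot\alpha)[\alpha]. \]
Moreover, the Maslov index of the boundary of a subsurface is its Euler characteristic. A separating system of curves has two sides, and the two resulting values differ by $\chi(S_g)$. This is the origin of the summand $\Z/\chi(S_g)\Z$ in the cobordism group. The computations of \cite{Per19} were corrected and completed by Rathel-Fournier \cite{RF23}. We only need the two facts above for the Maslov index, and we prove them below.

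We use the difference between the two sides as an obstruction. A fixed point of a diffeomorphism selects a side, so it lifts the action on Maslov indices from $\Z/\chi(S_g)\Z$ to $\Z$. We show that a realization of \eqref{eqn:relations} has so many fixed points that these lifts contradict each other.

The fixed points are forced by the commutation relations. Mapping classes which are Anosov on a subsurface were used to constrain their centralizers in \cite{Mar07} and \cite{FH09}, and hyperbolic periodic points were used for analytic actions by Cantat and Cerveau \cite{CC08}. The rigidity of centralizers along stable manifolds goes back to Kopell \cite{Kop70}. We combine these ideas to obtain a set of fixed points which carries the fundamental group of the whole subsurface (Theorem \ref{Theo:fixedsubsurface}).

\subsection{Outline of the paper}

In Section \ref{section:Maslov}, we define the integral lift of the action on Maslov indices and relate it to fixed sets.

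In Section \ref{section:centralizers}, we study commuting diffeomorphisms and prove Theorem \ref{Theo:fixedsubsurface}.

In Section \ref{section:construction}, we construct the six mapping classes and the manifold $M$. We then prove Theorems \ref{Theo:relations} and \ref{Theo:main}.

We refer to \cite{FM12} for standard facts on curves and mapping classes.

\section{The Maslov index and fixed points}\label{section:Maslov}

In the first subsection, we attach a cohomology class to a fixed point of a diffeomorphism in the Torelli group, and we compute it for certain products of Dehn twists. In the second, we show how the fixed set constrains this class.

\subsection{Action of the Torelli group on Maslov indices}

We choose the sign of the intersection pairing so that $T_\alpha$ acts on homology by $x\mapsto x+(x\cdot\alpha)[\alpha]$.

Let $p\in S_g$ and let $Z$ be a nowhere vanishing vector field on $S_g\setminus\{p\}$. The \emph{Maslov index} $\mu_Z(\gamma)\in\Z$ of an oriented immersed curve $\gamma$ in $S_g\setminus\{p\}$ is the number of turns of $\gamma'$ with respect to $Z$. This is Chillingworth's winding number \cite{Chi72}. It is invariant under regular homotopy in $S_g\setminus\{p\}$ and changes sign with the orientation of $\gamma$.

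The next lemma is the integral form of the two facts we take from \cite[Section 2.2]{Per19}. See also \cite{HJ89}.

\begin{lemma}\label{lemma:twist}
\begin{enumerate}[label=(\roman*)]
\item If $\alpha$ is embedded and $\beta$ is immersed in $S_g\setminus\{p\}$, then
\[ \mu_Z(T_\alpha\beta)=\mu_Z(\beta)+(\beta\cdot\alpha)\,\mu_Z(\alpha). \]
\item If $N\subset S_g\setminus\{p\}$ is a compact subsurface, the indices of its oriented boundary curves add up to $\chi(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Make $\beta$ transverse to $\alpha$. Up to regular homotopy, $T_\alpha\beta$ is obtained from $\beta$ by one surgery at each intersection point, with a copy of $\alpha$ or of $\alpha^{-1}$ according to the sign of the point. The two corners created by a surgery have opposite turning angles, so the indices add. This proves (i). Assertion (ii) is the Poincar\'e--Hopf theorem.
\end{proof}

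\begin{defi}
Let $c$ be a $C^1$ diffeomorphism of $S_g$ whose class lies in $\I_g$, and let $p\in\Fix(c)$. For an immersed curve $\gamma$ in $S_g\setminus\{p\}$, we put
\[ m_p(c)(\gamma)=\mu_Z(c\gamma)-\mu_Z(\gamma). \]
\end{defi}

Since $\mu_Z(c\gamma)=\mu_{c^*Z}(\gamma)$, this is the degree along $\gamma$ of the angle between two vector fields. So $m_p(c)$ is an element of $H^1(S_g\setminus\{p\},\Z)=H^1(S_g,\Z)$. It is known as the Chillingworth class (see \cite{Joh80}). A change of $Z$ adds a cohomology class $\eta$ to $\mu_Z$, and adds $c^*\eta-\eta=0$ to $m_p(c)$. Hence $m_p(c)$ does not depend on $Z$. The following properties are now clear from the definition.
\begin{itemize}
\item The class $m_p(c)$ only depends on the isotopy class of $c$ relative to $p$.
\item If $c$ and $c'$ both fix $p$, then $m_p(cc')=m_p(c)+m_p(c')$.
\item If $k$ is a diffeomorphism isotopic to the identity, then $m_{k(p)}(kck^{-1})=m_p(c)$.
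\end{itemize}

However, $m_p(c)$ does depend on $p$.

\begin{lemma}\label{lemma:twosides}
Let $\alpha,\alpha'$ be disjoint embedded curves which cut $S_g$ into two subsurfaces $N$ and $N'$, with $\partial N=\alpha-\alpha'$. Let $\delta$ be a separating curve and put $\varphi=T_\alpha T_{\alpha'}^{-1}T_\delta^{-1}$. If $q\in N$ and $q'\in N'$ lie outside the supports of the three twists, then
\[ m_{q'}(\varphi)(\beta)-m_{q}(\varphi)(\beta)=\chi(S_g)\,(\beta\cdot\alpha) \]
for every $\beta\in H_1(S_g,\Z)$.
\end{lemma}

\begin{proof}
The curve $\delta$ is null-homologous, and $\alpha,\alpha'$ are homologous. So, for either base point, Lemma \ref{lemma:twist} (i) shows that $\varphi$ changes the index of a curve $\beta$ by
\[ (\beta\cdot\alpha)\bigl(\mu_Z(\alpha)-\mu_Z(\alpha')\bigr). \]
For the base point $q'$, the last factor is $\chi(N)$ by Lemma \ref{lemma:twist} (ii). For the base point $q$, it is $-\chi(N')$. Finally, $\chi(N)+\chi(N')=\chi(S_g)$.
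\end{proof}

\subsection{Fixed sets}

The loops we will find in fixed sets are only continuous. We first record an elementary fact.

\begin{lemma}\label{lemma:simple}
Let $\Sigma$ be a closed surface and $\theta:H_1(\Sigma,\Z)\to\Z^n$ a morphism. If $\theta$ does not vanish on a loop $\gamma$, then it does not vanish on some simple closed curve contained in the image of $\gamma$.
\end{lemma}

\begin{proof}
In the cover of $\Sigma$ defined by $\theta$, the loop lifts to a path between two distinct points of a fibre. The image of this path contains an embedded arc with the same endpoints. Consider its non-degenerate subarcs whose endpoints lie in a common fibre. By compactness, and since distinct points of a fibre are uniformly far apart, one of them has minimal parameter length. Its projection is the required curve.
\end{proof}

\begin{lemma}\label{lemma:vanishing}
Let $c$ be a $C^1$ diffeomorphism whose class lies in $\I_g$, and let $\gamma$ be a loop in $\Fix(c)$. Then $m_p(c)(\gamma)=0$ for every $p\in\Fix(c)$.
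\end{lemma}

\begin{proof}
By Lemma \ref{lemma:simple}, applied to $\theta=m_p(c)$, we may assume that $\gamma$ is simple and homologically non-trivial. Push $\gamma$ slightly to its left. This gives an isotopy class of oriented curves in $S_g\setminus\{p\}$ which only depends on $\gamma$, whether or not $p$ lies on $\gamma$. Since $c$ fixes $p$ and $\gamma$ and preserves the orientation, it preserves this class. So a smooth representative and its image under $c$ have the same index.
\end{proof}

We call a compact connected subsurface $S\subset S_g$ \emph{essential} if it is $\pi_1$-injective and $\chi(S)<0$.

\begin{defi}
A path-connected subset $X\subset S_g$ \emph{carries} an essential subsurface $S$ if there is a path from a point $q\in S$ to a point $p\in X$ which transports $\pi_1(S,q)$ into the image of $\pi_1(X,p)\to\pi_1(S_g,p)$.
\end{defi}

Such a path then exists for all $q\in S$ and $p\in X$. In particular, every loop in $S$ is homologous to a loop in $X$.

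\begin{lemma}\label{lemma:normalization}
Let $\varphi$ be a diffeomorphism whose class lies in $\I_g$ and which is the identity on an essential subsurface $S$. Let $c$ be a $C^1$ diffeomorphism isotopic to $\varphi$, and assume that $X\subset\Fix(c)$ carries $S$. Then
\[ m_p(c)=m_q(\varphi)\qquad\text{for all } p\in X,\ q\in S. \]
\end{lemma}

\begin{proof}
Let $k$ be the end of an isotopy which starts at the identity and drags $q$ to $p$ along a path as in the definition. Both $c$ and $k\varphi k^{-1}$ fix $p$. Since they are isotopic, their actions on $\pi_1(S_g,p)$ differ by an inner automorphism. Both fix each element of the non-abelian subgroup $k_*\pi_1(S,q)$, whose centralizer is trivial. So the two actions are equal, and the two maps are isotopic relative to $p$. Therefore $m_p(c)=m_p(k\varphi k^{-1})=m_q(\varphi)$.
\end{proof}

\section{Fixed sets of commuting diffeomorphisms}\label{section:centralizers}

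A \emph{multitwist} is a product of powers of Dehn twists about pairwise disjoint curves. In this section, we show that a diffeomorphism isotopic to a multitwist has a large fixed set as soon as it commutes with a suitable second diffeomorphism.

\subsection{Preliminaries}

We will use four classical results. The first is Katok's theorem \cite{Kat80}. For this formulation, which says that the measure is supported in a homoclinic class, see \cite[Section 2]{BCS22}.

\begin{Theo}[Katok]\label{Theo:Katok}
Let $f$ be a $C^{1+}$ diffeomorphism of a closed surface and $\nu$ an ergodic invariant probability measure of positive entropy. There is a periodic orbit $O$ of hyperbolic saddles such that the support of $\nu$ lies in the closure of $W^s(O)\cap W^u(O)$.
\end{Theo}

Recall that the stable and unstable manifolds of a saddle are injectively immersed lines of class $C^{1+}$. The second result is the linearization of contractions and of their centralizers (see \cite{Kop70}).

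\begin{lemma}\label{lemma:linear}
Let $u$ be a $C^{1+}$ diffeomorphism of $\R$ such that all forward orbits converge to $0$ and $|u'(0)|<1$. There is a $C^1$ coordinate on $\R$, centred at $0$, in which every $C^1$ diffeomorphism commuting with $u$ is linear.
\end{lemma}

\begin{proof}
Put $a=u'(0)$. The derivative of $a^{-j}u^j$ at $t$ is $\prod_{i<j}u'(u^it)/a$. Since $u'$ is H\"older and $u^it\to0$ exponentially, this product converges locally uniformly to a positive function. So $a^{-j}u^j$ converges to a $C^1$ diffeomorphism which conjugates $u$ to $t\mapsto at$. In this coordinate, a diffeomorphism $v$ commuting with $u$ fixes $0$ and satisfies $v(t)=a^{-j}v(a^jt)\to v'(0)t$.
\end{proof}

\begin{lemma}[Ker\'ekj\'art\'o; see {\cite[Section 2]{CK94}}]\label{lemma:discs}
Let $D_1,\dots,D_n$ be closed topological discs in the plane. Each connected component of the intersection of their interiors is the interior of a Jordan curve contained in $\partial D_1\cup\dots\cup\partial D_n$.
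\end{lemma}

The last result is part of the theory of canonical reduction systems \cite{BLM83}.

\begin{lemma}\label{lemma:reduction}
\begin{enumerate}[label=(\roman*)]
\item Consider a multitwist with non-zero exponents about essential, pairwise non-isotopic curves. A simple closed curve whose isotopy class is periodic under it can be isotoped off the twisting curves.
\item Consider a mapping class which is pseudo-Anosov on an essential subsurface $S$ and the identity outside $S$. A simple closed curve whose isotopy class is periodic under it can be isotoped off $S$.
\end{enumerate}
\end{lemma}

\subsection{Existence of a fixed loop}

Let $\Sigma$ be a closed oriented surface of genus at least two. We fix classes $s,s'\in H_1(\Sigma,\Z)$ with $s\cdot s'\neq0$, and we put
\begin{equation}\label{eqn:theta}
\theta:H_1(\Sigma,\Z)\to\Z^2,\qquad \theta(x)=(x\cdot s,\ x\cdot s').
\end{equation}

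\begin{prop}\label{prop:fixedloop}
Let $f,c\in\Diff^{1+}(\Sigma)$ commute. We assume that
\begin{enumerate}[label=(\roman*)]
\item $\theta f_*=A\theta$ for a hyperbolic matrix $A\in\SL_2(\Z)$,
\item $\theta c_*=\theta$, and $c$ is isotopic to a multitwist.
\end{enumerate}
Then $\Fix(c)$ contains a loop on which $\theta$ does not vanish.
\end{prop}

\begin{proof}
The proof has four steps.
\begin{enumerate}
\item We build a semiconjugacy from $f$ to $A$ which is invariant under a power of $c$.
\item We find a loop, made of a stable and an unstable arc of $f$, on which $\theta$ does not vanish.
\item We show that a power of $c$ fixes this loop pointwise.
\item We pass from the power to $c$ itself.
\end{enumerate}

\medskip\noindent\textbf{First step.}
This is Franks' construction \cite{Fra70}. Choose a map $h_0:\Sigma\to T^2=\R^2/\Z^2$ which induces $\theta$. The map $h_0f-Ah_0$ is null-homotopic, so it lifts to a continuous map $r:\Sigma\to\R^2$. Consider the operator
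\[ L:C^0(\Sigma,\R^2)\to C^0(\Sigma,\R^2),\qquad L\eta=A\eta-\eta\circ f. \]
It is invertible, by a geometric series on each eigenline of $A$. The map $h=h_0+L^{-1}r$ induces $\theta$ and satisfies $hf=Ah$. Its degree is $\pm s\cdot s'\ne0$, so it is surjective.

The map $hc-h$ is null-homotopic as well. Let $\eta$ be a lift of it to $\R^2$. Since $c$ commutes with $f$, the function $L\eta$ takes values in $\Z^2$, so it is a constant $e$. As $L$ is injective, $\eta$ is the constant $(A-I)^{-1}e$, which is rational. Hence there is $\ell\geqslant1$ with
\begin{equation}\label{eqn:invariance}
h\circ c^{\ell}=h.
\end{equation}

\medskip\noindent\textbf{Second step.}
Since $h$ is surjective, the Lebesgue measure of $T^2$ is the image of a probability measure on $\Sigma$. By averaging, we can take this measure $f$-invariant. The Lebesgue measure is ergodic for $A$, so it is also the image of an ergodic component $\nu$. The entropy of $\nu$ is at least that of its image, hence positive.

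Let $O$ be the orbit given by Theorem \ref{Theo:Katok}. The support of $\nu$ maps onto $T^2$, so $h$ takes infinitely many values on $W^s(O)\cap W^u(O)$. Since $O$ is finite, there are $x,x'\in O$ and
\[ y,y'\in W^s(x)\cap W^u(x')\quad\text{with}\quad h(y)\neq h(y'). \]
Let $\sigma^s\subset W^s(x)$ and $\sigma^u\subset W^u(x')$ be the arcs from $y$ to $y'$. Lift $h\sigma^s$ and $h\sigma^u$ to $\R^2$, and call $v^s$ and $v^u$ the differences between the endpoints of the lifts. Both vectors are non-zero.

The vector attached in the same way to $f^j\sigma^s$ is $A^jv^s$. The diameter of $f^j\sigma^s$ tends to $0$ as $j\to+\infty$, so $v^s$ lies in the contracting eigenline of $A$. Similarly, $v^u$ lies in the expanding eigenline. Thus the value of $\theta$ on the loop $\sigma^s\cdot(\sigma^u)^{-1}$ is $v^s-v^u\neq0$. By Lemma \ref{lemma:simple}, there is a simple closed curve
\[ \gamma\subset\sigma^s\cup\sigma^u\quad\text{with}\quad\theta(\gamma)\neq0. \]

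\medskip\noindent\textbf{Third step.}
Let $n$ be the period of $O$. Consider the fixed points of $f^n$ at which the derivative has the same characteristic polynomial as at $x$. They form a closed set. It is discrete, since hyperbolic fixed points are isolated, so it is finite. It contains $O$ and is permuted by $c$. So there is a positive multiple $k$ of $\ell$ such that $c^k$ fixes $x$ and $x'$.

The map $c^k$ restricts to a $C^1$ diffeomorphism of the line $W^s(x)$, which commutes with the contraction $f^n$. In the coordinate of Lemma \ref{lemma:linear}, it is $t\mapsto\kappa t$. By \eqref{eqn:invariance}, we have $h(\kappa^jt)=h(t)$ for all $j\in\Z$. If $|\kappa|\neq1$, continuity at $0$ implies that $h$ is constant on $W^s(x)$. This contradicts $h(y)\neq h(y')$. So $\kappa=\pm1$.

The same argument, with $f^{-n}$, applies to $W^u(x')$. Hence $c^m$ fixes $\gamma$ pointwise, where $m=2k$.

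\medskip\noindent\textbf{Fourth step.}
The curves $f^j\gamma$ represent infinitely many isotopy classes, because $\theta(f^j\gamma)=A^j\theta(\gamma)$. So their geometric intersection numbers cannot all vanish. Choose $j$ such that $\gamma'=f^j\gamma$ has positive geometric intersection number with $\gamma$. The map $c^m$ fixes $\gamma'$ pointwise too.

Give $\Sigma$ a hyperbolic metric. By Lemma \ref{lemma:reduction} (i), $c$ is isotopic to a multitwist supported away from the geodesic representatives of $\gamma$ and $\gamma'$. Choose crossing lifts of these geodesics to the universal cover $\widetilde\Sigma$, and let $a,a'$ be the corresponding deck transformations. The multitwist has a lift which fixes both lines pointwise. Lifting the isotopy, we obtain a lift $\tilde c$ of $c$ which commutes with $a$ and $a'$.

Then $\tilde c$ descends to a homeomorphism $\bar c$ of the open annulus $\widetilde\Sigma/\langle a\rangle$, which preserves each end. The preimage of $\gamma$ in this annulus has a unique compact component $\bar\gamma$, and $\bar\gamma$ projects homeomorphically to $\gamma$. Therefore $\bar c^{\,m}$ fixes $\bar\gamma$ pointwise.

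Add a point $\infty$ at one end of the annulus to obtain a plane. The curves $\bar c^{\,i}\bar\gamma$, for $0\leqslant i<m$, bound discs which contain $\infty$ and are permuted by $\bar c$. Take the component of $\infty$ in the intersection of their interiors. By Lemma \ref{lemma:discs}, its boundary is a Jordan curve $J$. This curve is essential in the annulus and invariant under $\bar c$, and $\bar c^{\,m}$ is the identity on it.

The preimage of $J$ in $\widetilde\Sigma$ is a properly embedded line $\tilde J$. It is invariant under $a$ and $\tilde c$, and stays at bounded distance from the axis of $a$. The same construction for $\gamma'$ gives a line $\tilde J'$. Since the two axes cross, $\tilde J\cap\tilde J'$ is compact and non-empty. It is invariant under $\tilde c$. Moreover, $\tilde c$ preserves the orientation of $\tilde J$, as it commutes with $a$. So $\tilde c$ fixes the first point of $\tilde J\cap\tilde J'$ along $\tilde J$.

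Thus $\bar c$ restricts to a periodic, orientation-preserving homeomorphism of the circle $J$ with a fixed point. This restriction is the identity. The projection of $J$ to $\Sigma$ is a loop in $\Fix(c)$ which is freely homotopic to $\gamma$.
\end{proof}

\subsection{From a fixed loop to a fixed subsurface}

An element of the Torelli group never satisfies hypothesis (i) of Proposition \ref{prop:fixedloop}. For this reason, we allow a double cover.

\begin{defi}\label{defi:admissible}
Let $S\subset S_g$ be an essential subsurface with connected boundary. A diffeomorphism $\psi$ supported in $S$ is \emph{admissible on $S$} if its class is pseudo-Anosov on $S$, and if there are
\begin{itemize}
\item a connected cover $\pi:\Sigma\to S_g$ of degree one or two, trivial over $S_g\setminus S$,
\item a lift $\psi'$ of $\psi$ supported in $\pi^{-1}(S)$,
\item closed curves $s,s'$ in $\pi^{-1}(S)$ with $s\cdot s'\neq0$,
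\end{itemize}
such that the morphism \eqref{eqn:theta} satisfies $\theta\psi'_*=A\theta$ for a hyperbolic matrix $A\in\SL_2(\Z)$.
\end{defi}

\begin{lemma}\label{lemma:admissible}
Let $S\subset S_g$ be an essential subsurface with one boundary component. If $S$ has genus one or two, there is an admissible diffeomorphism on $S$. In genus two, its class can be chosen in $\I_g$.
\end{lemma}

\begin{proof}
We will take $\psi=T_\alpha T_\beta^{-1}$, where $\alpha$ and $\beta$ fill $S$. This class is pseudo-Anosov on $S$ by Thurston's construction \cite[Section 14.1]{FM12}. We will arrange that the two twists lift to maps which act on $H_1(\Sigma,\Z)$ by
\[ x\mapsto x+d\,(x\cdot s)\,s,\qquad x\mapsto x+d\,(x\cdot s')\,s', \]
where $d$ is the degree of the cover and $s\cdot s'\ne0$. With $e=d\,(s\cdot s')$, we then have
\[ A=\begin{pmatrix}1&0\\e&1\end{pmatrix}\begin{pmatrix}1&e\\0&1\end{pmatrix}. \]
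Its trace is $2+e^2>2$, as required.

In genus one, take $\Sigma=S_g$, and let $s=\alpha$ and $s'=\beta$ be curves of $S$ which meet once.

In genus two, let $\alpha$ cut $S$ into a one-holed torus and a two-holed torus. Choose a non-separating curve in each piece. Take a class $\varepsilon\in H^1(S_g,\Z/2)$ which equals $1$ on both curves and vanishes on $S_g\setminus S$. It defines the double cover $\Sigma$. Let $s$ be one of the two lifts of $\alpha$.

Let $\xi$ be the band sum of the two non-separating curves along an arc which crosses $\alpha$ once. Then $\varepsilon(\xi)=0$, so $\xi$ has two lifts $\xi_1,\xi_2$. The curve $\alpha$ cuts $\xi$ into two arcs. Each lift of either arc joins the two different lifts of $\alpha$, by the choice of $\varepsilon$. So $s\cdot\xi_i=\pm1$, and
\[ s\cdot T_{\xi_1}T_{\xi_2}(s)=(s\cdot\xi_1)^2+(s\cdot\xi_2)^2=2. \]

Now let $\omega$ be a diffeomorphism supported in $S$ and pseudo-Anosov on $S$. After passing to a power, it has a lift $\omega'$ which acts trivially on $H_1(\Sigma,\Z/3)$. For large $j$, the curves $\alpha$ and $\beta=\omega^jT_\xi(\alpha)$ fill $S$. The lift $s'=\omega'^jT_{\xi_1}T_{\xi_2}(s)$ of $\beta$ satisfies $s\cdot s'\equiv2\pmod 3$.

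Both $\alpha$ and $\beta$ separate $S_g$, so the class of $\psi$ lies in $\I_g$. For the same reason, the two lifts of each curve have opposite homology classes. So the product of the twists about these two lifts acts as stated, with $d=2$.
\end{proof}

We can now state the result which will be used in the next section.

\begin{Theo}\label{Theo:fixedsubsurface}
Let $\psi$ be admissible on $S$, and let $\varphi$ be a multitwist supported in $S_g\setminus S$. Let $f,c\in\Diff^{1+}(S_g)$ be commuting diffeomorphisms, isotopic to $\psi$ and $\varphi$ respectively. Then some path-connected subset of $\Fix(c)$ carries $S$.
\end{Theo}

\begin{proof}
We use the notation of Definition \ref{defi:admissible}. The map $\varphi$ lifts to a multitwist $\varphi'$ supported outside $\pi^{-1}(S)$. It commutes with $\psi'$ and satisfies $\theta\varphi'_*=\theta$. Lifting the isotopies gives lifts $f'$ and $c'$ of $f$ and $c$. Their commutator is a deck transformation isotopic to the identity, hence trivial.

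By Proposition \ref{prop:fixedloop}, there is a loop $\gamma'\subset\Fix(c')$ with $\theta(\gamma')\ne0$. Its homology class has an infinite orbit under $f'$. A free homotopy class in $S_g$ has finitely many lifts to $\Sigma$, so the free homotopy class of $\gamma=\pi\gamma'$ has an infinite orbit under $f$. In particular, $\gamma$ cannot be homotoped off $S$. Since $f$ commutes with $c$, all the loops $f^j\gamma$, for $j\in\Z$, lie in $\Fix(c)$.

Fix a hyperbolic metric. Let $G_n$ be the union of the geodesic representatives of the $f^j\gamma$ for $|j|\leqslant n$. Let $Y_n$ be the subsurface which they fill, that is, a regular neighbourhood of $G_n$ together with its complementary discs. This increasing sequence of $\pi_1$-injective subsurfaces is eventually constant up to isotopy. Call its limit $Y$. Up to isotopy, $Y_{n-1}\subset f(Y_n)\subset Y_{n+1}$. So the isotopy class of $Y$ is invariant under $f$.

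The components of $\partial Y$ are therefore periodic under $\psi$. By Lemma \ref{lemma:reduction} (ii), we can isotope $\partial Y$ off $S$. Then $S$ is contained in $Y$ or disjoint from it. The second case is excluded, since $\gamma$ is homotopic into $Y$. Hence, for large $n$, a connected component $G$ of $G_n$ carries $S$.

It remains to replace the geodesics by the loops themselves. Let $\widetilde G$ be a component of the preimage of $G$ in the universal cover. Its stabilizer $H$ contains a conjugate of $\pi_1(S)$. So $\widetilde G$ is a union of more than one geodesic line, and any two of its lines are joined by a finite chain of crossing lines. Let $\widetilde X$ be the union of the bi-infinite lifts of the loops $f^j\gamma$, $|j|\leqslant n$, which have the same endpoints at infinity as a line of $\widetilde G$. Two such lifts meet whenever the corresponding lines cross. So $\widetilde X$ is path-connected. It is also invariant under $H$. Its projection is contained in $\Fix(c)$ and carries $S$.
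\end{proof}

\section{Construction of the non-flat bundles}\label{section:construction}

Throughout this section, we fix $k\in\{1,2\}$ and $g\geqslant3k$. The value $k=2$ is used for the statements about the Torelli group.

\subsection{A relation between three multitwists}

Remove from a round disc four small round discs, centred at the vertices of a square. We obtain a five-holed sphere $P$. Call $d_0$ its outer boundary and $d_1,d_2,d_3,d_4$ its inner boundary curves, in cyclic order. For a set $I$ of two or three indices in $\{1,2,3,4\}$, let $d_I$ be the boundary of a small neighbourhood of the convex hull of the corresponding holes. We write $T_i$ and $T_I$ for the Dehn twists about $d_i$ and $d_I$.

We build $S_g$ by gluing three connected oriented surfaces to $P$:
\begin{itemize}
\item a surface $R_0$ of genus $g-2k$ with boundary $d_0$,
\item a surface $R_1$ of genus $k-1$ with boundary $d_1\cup d_2$,
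\item a surface $R_2$ of genus $k-1$ with boundary $d_3\cup d_4$.
\end{itemize}
We define three multitwists, supported in thin annuli, by
\[ \varphi_0=T_{14}^{-1}T_{23},\qquad \varphi_1=T_{124}T_3^{-1}T_{12}^{-1},\qquad \varphi_2=T_{234}T_1^{-1}T_{34}^{-1}. \]

\begin{lemma}\label{lemma:relation}
The classes of $\varphi_0,\varphi_1,\varphi_2$ lie in $\I_g$. Moreover, $\varphi_1\varphi_0$ is isotopic to $\varphi_2$ relative to $R_0$.
\end{lemma}

\begin{proof}
The curves $d_{12}$ and $d_{34}$ separate $S_g$. Each of the pairs $(d_{14},d_{23})$, $(d_{124},d_3)$ and $(d_{234},d_1)$ bounds the union of $R_0$ with a pair of pants. This proves the first assertion.

The triangles $(1,2,4)$ and $(3,4,2)$ have the same orientation. So, if we number the holes in the appropriate direction, the lantern relation \cite[Section 5.1]{FM12} gives
\[ T_{12}T_{24}T_{14}=T_1T_2T_4T_{124},\qquad T_{34}T_{24}T_{23}=T_2T_3T_4T_{234}. \]
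These hold in the mapping class group of $P$ relative to its boundary, where $T_1,\dots,T_4$ are central. Solving both equations for $T_{24}$ and cancelling $T_2T_4$, we obtain
\[ T_{12}^{-1}T_{124}T_1T_{14}^{-1}=T_{34}^{-1}T_{234}T_3T_{23}^{-1}. \]
Multiplying on the right by $T_{23}T_1^{-1}T_3^{-1}$ gives $\varphi_1\varphi_0=\varphi_2$.
\end{proof}

\subsection{Three subsurfaces}

We now choose subsurfaces $V_0,V_1,V_2$ of genus $k$, each with one boundary component, such that $V_i$ is disjoint from the support of $\varphi_i$.

Let $V_1$ be the side of $d_{12}$ which contains $R_1$, and let $V_2$ be the side of $d_{34}$ which contains $R_2$. We remove a collar from each of them, so that they miss the supports of $\varphi_1$ and $\varphi_2$ respectively. Choose a curve $b_1\subset V_1$ which crosses $d_1$ and $d_2$ once each, and a curve $b_2\subset V_2$ which crosses $d_3$ and $d_4$ once each. With suitable orientations, $[d_{23}]=[d_2]+[d_3]$ and $[d_{124}]=\pm[d_3]$. Hence
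\begin{equation}\label{eqn:intersections}
b_1\cdot d_{23}=\pm1,\qquad b_2\cdot d_{124}=\pm1.
\end{equation}

Let $W$ be the side of $d_{14}\cup d_{23}$ which contains $R_0$, with collars removed so that it misses the support of $\varphi_0$. Its genus is $g-2k\geqslant k$. Let $b_0\subset W$ be the band sum of a non-separating curve of $R_0$ with a curve parallel to $d_{23}$. Since $b_1$ is disjoint from $R_0$, we have
\begin{equation}\label{eqn:crossing}
b_0\cdot b_1=\pm1.
\end{equation}
The curve $b_0$ does not separate $W$. By the change of coordinates principle \cite[Section 1.3]{FM12}, it lies in a subsurface $V_0\subset W$ of genus $k$ with one boundary component.

For $i=0,1,2$, let $\psi_i$ be an admissible diffeomorphism on $V_i$, given by Lemma \ref{lemma:admissible}. If $k=2$, we take its class in $\I_g$. The supports of $\varphi_i$ and $\psi_i$ are disjoint. Together with Lemma \ref{lemma:relation}, this shows that the six mapping classes satisfy \eqref{eqn:relations}.

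\subsection{Proof of Theorem \ref{Theo:relations}}

\begin{proof}
Suppose that there are $c_i,f_i\in\Diff^{1+}(S_g)$, isotopic to $\varphi_i$ and $\psi_i$ respectively, with
\[ c_1c_0=c_2,\qquad c_if_i=f_ic_i\quad(i=0,1,2). \]
By Theorem \ref{Theo:fixedsubsurface}, there are path-connected sets $X_i\subset\Fix(c_i)$ which carry $V_i$. In particular, $X_i$ contains a loop homologous to $b_i$.

By \eqref{eqn:crossing}, there is a point $p\in X_0\cap X_1$. It is fixed by $c_0$ and $c_1$, hence by $c_2$. We compute $m_p(c_2)(b_2)$ in two ways.

First, $\Fix(c_2)$ contains a loop homologous to $b_2$. So Lemma \ref{lemma:vanishing} gives
\begin{equation}\label{eqn:zero}
m_p(c_2)(b_2)=0.
\end{equation}

Second, choose $q_1\in V_1$ and $q_0\in V_0\cap R_0$. The latter set is not empty, since $V_0$ has positive genus and $W\setminus R_0$ is planar. By Lemma \ref{lemma:normalization},
\[ m_p(c_2)=m_p(c_1)+m_p(c_0)=m_{q_1}(\varphi_1)+m_{q_0}(\varphi_0). \]
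The relation of Lemma \ref{lemma:relation} holds relative to $q_0$. So $m_{q_0}(\varphi_0)=m_{q_0}(\varphi_2)-m_{q_0}(\varphi_1)$, and
\[ m_p(c_2)=m_{q_0}(\varphi_2)+\bigl(m_{q_1}(\varphi_1)-m_{q_0}(\varphi_1)\bigr). \]
We evaluate this on $b_2$. The first term vanishes, because $\varphi_2$ fixes $b_2$ pointwise. The points $q_0$ and $q_1$ lie on opposite sides of $d_{124}\cup d_3$. So Lemma \ref{lemma:twosides} and \eqref{eqn:intersections} give
\[ m_p(c_2)(b_2)=\pm\chi(S_g)\neq0. \]
This contradicts \eqref{eqn:zero}.
\end{proof}

\subsection{The base and proof of Theorem \ref{Theo:main}}\label{subsection:base}

\begin{proof}
Let $Q$ be a pair of pants. Its three boundary curves, suitably oriented and based, give elements $x_0,x_1,x_2$ of $\pi_1(Q)$ with $x_1x_0=x_2$. Call $t$ the class of the circle factor in $Q\times S^1$. For $i=0,1,2$, let $F_i$ be a one-holed torus, with fundamental group freely generated by $y_i,z_i$ and with boundary $[y_i,z_i]$.

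Glue $F_i\times S^1$ to the $i$-th boundary torus of $Q\times S^1$ by exchanging the two factors. So the circle factor of $F_i\times S^1$ is identified with $x_i$, and $\partial F_i$ is identified with $t$. The result is a closed graph manifold $M$, which does not depend on $g$. It is orientable, since orientable pieces are glued according to a tree. It is aspherical, since aspherical pieces are glued along $\pi_1$-injective tori.

By van Kampen's theorem, $\pi_1(M)$ is generated by $t$ and the $x_i,y_i,z_i$, with relations
\[ x_1x_0=x_2,\qquad [x_i,t]=[x_i,y_i]=[x_i,z_i]=1,\qquad [y_i,z_i]=t\qquad(i=0,1,2). \]
By \eqref{eqn:relations}, there is a morphism $\rho:\pi_1(M)\to\Mod(S_g)$ with
\[ \rho(x_i)=\varphi_i,\qquad\rho(y_i)=\psi_i,\qquad\rho(z_i)=\rho(t)=1. \]
It is the monodromy of a smooth oriented $S_g$-bundle over $M$. For $k=2$, its image lies in $\I_g$.

A lift of $\rho$ to $\Diff^{1+}(S_g)$ would send the $x_i$ and $y_i$ to representatives of the $\varphi_i$ and $\psi_i$ which satisfy \eqref{eqn:relations}. By Theorem \ref{Theo:relations}, there is no such lift. So the bundle is not $C^{1+}$-flat.
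\end{proof}

\begin{thebibliography}{BLM83}

\bibitem[Ab08]{Ab08} M.~Abouzaid, \emph{On the Fukaya categories of higher genus surfaces}, Adv. Math. 217 (2008).

\bibitem[BCS13]{BCS13} M.~Bestvina, T.~Church and J.~Souto, \emph{Some groups of mapping classes not realized by diffeomorphisms}, Comment. Math. Helv. 88 (2013).

\bibitem[BCS22]{BCS22} J.~Buzzi, S.~Crovisier and O.~Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. 195 (2022).

\bibitem[BLM83]{BLM83} J.~Birman, A.~Lubotzky and J.~McCarthy, \emph{Abelian and solvable subgroups of the mapping class groups}, Duke Math. J. 50 (1983).

\bibitem[CC08]{CC08} S.~Cantat and D.~Cerveau, \emph{Analytic actions of mapping class groups on surfaces}, J. Topol. 1 (2008).

\bibitem[Chi72]{Chi72} D.~Chillingworth, \emph{Winding numbers on surfaces, I}, Math. Ann. 196 (1972).

\bibitem[CK94]{CK94} A.~Constantin and B.~Kolev, \emph{The theorem of Ker\'ekj\'art\'o on periodic homeomorphisms of the disc and the sphere}, Enseign. Math. 40 (1994).

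\bibitem[CM20]{CM20} L.~Chen and V.~Markovic, \emph{Non-realizability of the Torelli group as area-preserving homeomorphisms}, J. Lond. Math. Soc. 102 (2020).

\bibitem[EE69]{EE69} C.~Earle and J.~Eells, \emph{A fibre bundle description of Teichm\"uller theory}, J. Differential Geom. 3 (1969).

\bibitem[FH09]{FH09} J.~Franks and M.~Handel, \emph{Global fixed points for centralizers and Morita's theorem}, Geom. Topol. 13 (2009).

\bibitem[FM12]{FM12} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[Fra70]{Fra70} J.~Franks, \emph{Anosov diffeomorphisms}, Proc. Sympos. Pure Math. 14 (1970).

\bibitem[HJ89]{HJ89} S.~Humphries and D.~Johnson, \emph{A generalization of winding number functions on surfaces}, Proc. London Math. Soc. 58 (1989).

\bibitem[Joh80]{Joh80} D.~Johnson, \emph{An abelian quotient of the mapping class group $\mathcal I_g$}, Math. Ann. 249 (1980).

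\bibitem[Kat80]{Kat80} A.~Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

\bibitem[KM05]{KM05} D.~Kotschick and S.~Morita, \emph{Signatures of foliated surface bundles and the symplectomorphism groups of surfaces}, Topology 44 (2005).

\bibitem[Kop70]{Kop70} N.~Kopell, \emph{Commuting diffeomorphisms}, Proc. Sympos. Pure Math. 14 (1970).

\bibitem[Mar07]{Mar07} V.~Markovic, \emph{Realization of the mapping class group by homeomorphisms}, Invent. Math. 168 (2007).

\bibitem[Mor87]{Mor87} S.~Morita, \emph{Characteristic classes of surface bundles}, Invent. Math. 90 (1987).

\bibitem[MT19]{MT19} K.~Mann and B.~Tshishiku, \emph{Realization problems for diffeomorphism groups}, Proc. Sympos. Pure Math. 102 (2019).

\bibitem[Nar17]{Nar17} S.~Nariman, \emph{Stable homology of surface diffeomorphism groups made discrete}, Geom. Topol. 21 (2017).

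\bibitem[Per19]{Per19} A.~Perrier, \emph{Lagrangian cobordism groups of higher genus surfaces}, arXiv:1901.06002.

\bibitem[RF23]{RF23} D.~Rathel-Fournier, \emph{Unobstructed Lagrangian cobordism groups of surfaces}, arXiv:2307.03124.

\end{thebibliography}

\end{document}
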